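\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pr}{\noindent{\bf\textit{Proof: }}}
\newcommand{\cqfd}{\hfill$\square$\par\medskip}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{ex}{Example}[section]

\title{\bf The optimal fractional smoothing effect\\ for rich systems of conservation laws\\ with degenerate fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\begin{abstract}
We prove a smoothing effect for bounded entropy solutions of one-di\-men\-sional systems with Riemann coordinates, in particular $2\times2$ systems, without genuine nonlinearity. If a characteristic field has degeneracy $p$, its Riemann invariant satisfies a $BV^s$ estimate with $s=1/(p+1)$, up to a logarithm, and gains every derivative of order $\sigma<s$ in $L^{p+1}$. For small oscillations nothing is assumed on the nonlinearity of the other fields. For large oscillations it suffices that the set of entropy solutions be compact. This covers DiPerna's solutions of nonlinear elasticity with an inflection point. An explicit example shows that the exponent $1/(p+1)$ is optimal. The scalar exponent $1/p$ of Lions, Perthame and Tadmor is therefore false for systems.
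\end{abstract}

\noindent{\bf AMS Classification}: 35L65, 35L67, 35B65, 74J30.

\medskip
\noindent{\bf Key words}: fractional $BV$ spaces, smoothing effect, rich systems, entropy solution, compensated compactness, nonlinear elasticity.

\section{Introduction}

Nonlinearity regularizes the entropy solutions of a scalar conservation law. For a uniformly convex flux, bounded data become $BV$ \cite{Ol}. When $f''$ vanishes to order $p-1$, the gain is $1/p$ derivative. This exponent was predicted by Lions, Perthame and Tadmor \cite{LPT} and obtained in one dimension by Jabin \cite{Ja}. Bourdarias, Gisclon and Junca \cite{BGJ} showed for convex fluxes that the solution lies in the fractional space $BV^{1/p}$, and Marconi \cite{Ma1} removed the convexity assumption.

Much less is known for systems. Glimm and Lax \cite{GL} construct solutions which become $BV$, for genuinely nonlinear $2\times2$ systems and small data. Small $BV^s$ data are treated in \cite{HJ,Gl}, where regularity is propagated rather than gained. For large bounded data, solutions come from compensated compactness \cite{Ta,DP,Se1,Se2}, which gives no modulus of continuity.

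The closest results are recent. For genuinely nonlinear $2\times2$ systems, Ancona, Marconi and Talamini \cite{AMT1} prove vanishing mean oscillation outside a set of dimension one, and Talamini obtains time continuity, decay \cite{T1} and strong traces \cite{T2}. A fractional estimate is proved in \cite{AMT2} for isentropic gas dynamics with $\gamma=3$, whose Riemann invariants solve Burgers equations with a source. We have not found in the literature a fractional estimate for all bounded entropy solutions of a general class of coupled systems.

We prove such an estimate for rich systems, that is, systems with Riemann coordinates $w_1,\dots,w_n$. If the $i$-th field has degeneracy at most $p$, it gives locally
\[
\iint|w_i(t,x+\ell)-w_i(t,x)|^{p+1}\,dx\,dt\le C\,\ell\,|\log\ell|^{p+3}.
\]
More precisely:
\begin{itemize}
\item the estimate holds for all entropy solutions of small oscillation, even if the other fields are linearly degenerate;
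\item it holds for large solutions as soon as the entropy solutions form a compact set, so that compensated compactness automatically comes with a rate;
\item all bounded entropy solutions of $y_{tt}=(y_x+y_x^3)_x$ have $y_t,y_x\in W^{\sigma,3}_{loc}$ for every $\sigma<1/3$;
\item the exponent $1/(p+1)$ cannot be improved, even in $L^1$.
\end{itemize}
The loss with respect to the scalar case occurs because the entropy dissipated by the other families acts on $w_i$ as a source, and this source may be rough.

The proof follows oscillations backward in time. We use the one-sided entropies of Perthame and Tzavaras \cite{PT}, and a version of the Lagrangian representation of \cite{BBM,Ma2}, which was brought to systems in \cite{AMT1}. Counting oscillations by bounding their size from below is an idea of the scalar theory \cite{Ma1}. The new point is that no monotonicity of the speed is needed. The entropy flux through a single curve cannot be small at all levels, and this forces the mass of an oscillation to double backward in time, unless a comparable amount of entropy is dissipated.

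Section \ref{srich} presents rich systems and their entropies. Section \ref{sback} proves the backward stability of oscillations. The smoothing effect is stated and proved in Section \ref{ssm}, and its optimality in Section \ref{sopt}.

\section{Rich systems}\label{srich}

\subsection{Definitions}

We consider the system
\begin{equation}\label{sys}
\partial_tu+\partial_xf(u)=0,
\end{equation}
where $f$ is $C^\infty$ on an open set $\mathcal O\subset\R^n$, under two standing assumptions.
\begin{description}
\item[(H1)] There are smooth coordinates $(w_1,\dots,w_n)$ on $\mathcal O$ with $Dw_i\,Df=\lambda_i\,Dw_i$. The states lie in a compact set $K\subset\mathcal O$ which is a box $\prod_i[w_i^-,w_i^+]$ in these coordinates, and $\max_K\lambda_i<\min_K\lambda_{i+1}$.
\item[(H2)] There is an entropy pair $(\eta^*,q^*)$ with $D^2\eta^*>0$ on $K$.
\end{description}
Entropy pairs are the solutions of $\partial_{w_j}q=\lambda_j\partial_{w_j}\eta$, $1\le j\le n$. Hessians are taken in the variable $u$. Every strictly hyperbolic $2\times2$ system satisfies (H1) and (H2) near each state.

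\begin{definition}[entropy solution]
Let $\Omega\subset\R_t\times\R_x$ be open. A measurable map $u:\Omega\to K$ is an entropy solution if $\partial_t\eta(u)+\partial_xq(u)\le0$ for every smooth entropy pair on $K$ with $D^2\eta\ge0$. Its dissipation is the nonnegative measure
\[
S=-\partial_t\eta^*(u)-\partial_xq^*(u).
\]
We say that \textbf{(C)} holds if the set of entropy solutions on a square is relatively compact in $L^1_{loc}$.
\end{definition}

Strong limits of solutions of $\partial_tu+\partial_xf(u)=\eps\partial_x^2u$ with values in $K$ are entropy solutions. Testing against a cutoff shows that the mass of $S$ on a compact set is bounded independently of $u$. By scaling and covering, (C) implies compactness on every $\Omega$.

As in \cite{BGJ}, for $0<s\le1$ we write
\[
TV^sg\{I\}=\sup_{x_0<\dots<x_m\in I}\ \sum_{j}|g(x_j)-g(x_{j-1})|^{1/s}.
\]
We denote by $P_\ell g$ the step function equal to the mean of $g$ on each cell $[j\ell,(j+1)\ell[$, and we set $r_\pm=\max(\pm r,0)$. The constants $c,C>0$ never depend on the solution.

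\subsection{Degenerate nonlinear fields}

\begin{definition}[degeneracy of a field]
The $i$-th field has degeneracy at most $p$ on $K$ if $\max_{1\le j\le p}|\partial_{w_i}^j\lambda_i|>0$ at every point of $K$.
\end{definition}

For a smooth convex scalar flux this is the degeneracy of \cite{BGJ}. The case $p=1$ is genuine nonlinearity. For $p\ge2$ the sign of $\partial_{w_i}\lambda_i$ may change.

\begin{ex}[nonlinear elasticity]\label{elas}\rm
Consider
\begin{equation}\label{el}
\partial_te-\partial_xv=0,\qquad\partial_tv-\partial_x\Sigma(e)=0,\qquad\inf\Sigma'>0 .
\end{equation}
Here $w_{1,2}=v\pm\int_0^e\sqrt{\Sigma'}$, $\lambda_{1,2}=\mp\sqrt{\Sigma'}$ and $\partial_{w_i}\lambda_i=-\Sigma''/(4\Sigma')$. Assumptions (H1) and (H2) hold on every box, with $\eta^*=v^2/2+\int_0^e\Sigma$. If $\Sigma''$ vanishes only at $0$, to order $p-1$, both fields have degeneracy at most $p$. For $\Sigma(e)=e+e^3$ we have $p=2$.
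\end{ex}

\subsection{One-sided entropies}

Fix $i$ and write $w=w_i$, $w^\pm=w_i^\pm$, $\lambda=\lambda_i$, $z=(w_j)_{j\ne i}$ and $|z|=\sum_{j\ne i}|w_j|$. We use two classical facts on rich systems, see \cite[Chapter 12]{Se2} and \cite{Ts}.
\begin{itemize}
\item On each hyperplane $w=\xi$, the linear system $\partial_{w_j}(\lambda N)=\lambda_j\partial_{w_j}N$, $j\ne i$, is completely integrable. So it has a positive solution with $N=1$ at any given point.
\item An entropy is uniquely determined by its restrictions to the coordinate lines through a point, and these may be prescribed freely. It depends smoothly on the data and on the point. Uniqueness also holds for the equations with $j\neq i$ on a hyperplane $w=\xi$.
\end{itemize}
The problem is linear, so these statements hold on the whole box. For $n=2$ they reduce to an ordinary differential equation and a Goursat problem.

Given $(\xi,\bar z)\in K$, take $N$ with $N(\xi,\bar z)=1$. Let $\Theta_\xi$ be the entropy equal to $1$ on the line $z=\bar z$, and to $N$ on the other coordinate lines through $(\xi,\bar z)$. By uniqueness, $\Theta_\xi=N$ on the hyperplane $w=\xi$. For a suitable additive constant in its flux $\Xi_\xi$, we get
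\begin{align}
&\Theta_\xi>0,\quad\Xi_\xi=\lambda\,\Theta_\xi&&\text{on }\{w=\xi\},\label{T1}\\
&\Theta_\xi=1,\quad\Xi_\xi=\lambda(\xi,\bar z)&&\text{on }\{z=\bar z\}.\label{T2}
\end{align}
These functions are smooth in $(\xi,\bar z,u)$. They are the entropies of \cite{PT,AMT1}, except that the reference line $z=\bar z$ is left free.

Fix $\beta>0$ such that the intervals $[a_j,b_j]=[\min_K\lambda_j-\beta,\max_K\lambda_j+\beta]$ are disjoint, and put $R=2+2\max_j(|a_j|+|b_j|)$. For $k\in[w^-,w^+]$ and a constant $\Lambda>0$, define
\begin{equation}\label{Vk}
V^k=(\eta^k,q^k)=\int_k^{\max(w,k)}e^{\Lambda\xi}\,(\Theta_\xi,\Xi_\xi)\,d\xi .
\end{equation}

\begin{lemma}\label{lent}
There are $\Lambda$ and $M$, independent of $k$ and $\bar z$, such that
\[
M^{-1}(w-k)_+\le\eta^k\le M(w-k)_+,\qquad|q^k-\lambda\eta^k|\le\min\big(\beta,M(w-k)_+\big)\,\eta^k ,
\]
and every entropy solution satisfies $\partial_t\eta^k(u)+\partial_xq^k(u)\le MS$.
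\end{lemma}

\pr
by \eqref{T1}, $\Theta_\xi(u)=\Theta_w(u)+O(|w-\xi|)$ with $\Theta_w(u)\ge c$, and $\Xi_\xi-\lambda\Theta_\xi=O(|w-\xi|)$. The mean of $w-\xi$ on $[k,w]$ for the weight $e^{\Lambda\xi}$ is at most $\min(1/\Lambda,w-k)$. This gives the pointwise bounds when $\Lambda$ is large.

For a smooth function $\varphi$, the pair $\int_{w^-}^w\varphi(\xi)(\Theta_\xi,\Xi_\xi)\,d\xi$ is an entropy pair, again by \eqref{T1}. The Hessian of its entropy is
\[
\varphi'(w)\,\Theta_w(u)\,Dw\otimes Dw+O(\|\varphi\|_\infty).
\]
If $\varphi$ is nondecreasing, this entropy becomes convex after adding $C\|\varphi\|_\infty\eta^*$. It remains to approximate $e^{\Lambda\xi}\mathbf 1_{\xi>k}$ by such functions.
\cqfd

Changing $w$ into $-w$ gives pairs $U^k$ with the same properties relative to $(w-k)_-$. Nonlinearity enters only through the next lemma.

\begin{lemma}\label{lnl}
Assume that the $i$-th field has degeneracy at most $p$. There are $\eps_0,c>0$ such that, if $\mu$ is a probability measure on $K\times[-R,R]$ with $\int|z-\bar z|\,d\mu\le\eps_0$, then the function
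\[
G(\xi)=\int\big(\Xi_\xi(u)-\alpha\,\Theta_\xi(u)\big)\,d\mu(u,\alpha)
\]
satisfies $\max_{1\le j\le p}|G^{(j)}(\xi)|\ge c$ for all $\xi\in[w^-,w^+]$.
\end{lemma}

\pr
by \eqref{T2}, $G^{(j)}(\xi)=\partial_w^j\lambda(\xi,\bar z)+O(\eps_0)$ for $1\le j\le p$.
\cqfd

The same $\eps_0$ serves for every box contained in $K$.

\subsection{A criterion for compactness}

For genuinely nonlinear systems and for elasticity, property (C) goes back to DiPerna and Serre \cite{DP,Se1,Se2}. We include a version of their argument in the form that we need.

\begin{proposition}\label{pcomp}
Assume that all fields have finite degeneracy. Assume that every box $K'\subset K$ which is not a point has a direction $i$ of positive width, and a face orthogonal to it, on which $\partial_{w_i}\lambda_i$ does not change sign and vanishes at most at one point. Then {\rm(C)} holds.

This is the case if all fields are genuinely nonlinear, and for \eqref{el} if $\Sigma''$ has a single zero, of finite order.
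\end{proposition}

\pr
every smooth entropy is a difference of two convex entropies, so its production is a locally bounded measure. By Murat's lemma and the div--curl lemma \cite{Ta,Se2}, the Young measure $\nu$ of a sequence of entropy solutions satisfies, at almost every point,
\[
\langle V\wedge W\rangle=\langle V\rangle\wedge\langle W\rangle
\]
for all smooth entropy pairs, and hence for their uniform limits. Suppose that the smallest box $K'$ containing the support of $\nu$ is not a point. Let $[w',w'']$ be its side in the direction $i$ given by the assumption. By symmetry, the face is $w=w''$.

Take $w'<l<\xi<k<w''$. Then $U^l\wedge V^\xi=U^l\wedge V^k=0$ pointwise, while $\langle U^l\rangle\ne0$. So $\langle V^\xi\rangle$ and $\langle V^k\rangle$ are parallel, and $\langle V^\xi\wedge V^k\rangle=0$. Here $V^\xi$ may be built with any $\bar z$, while we keep a fixed one for $V^k$. Differentiate in $\xi$, divide by $\langle\eta^k\rangle$ and let $k\to w''$. By Lemma \ref{lent}, a limit $\mu$ of $\eta^k\nu/\langle\eta^k\rangle$ is a probability measure on the face such that
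\[
G(\xi)=\int(\Xi_\xi-\lambda\Theta_\xi)\,d\mu=0\qquad\text{for all }\xi\in[w',w'']\text{ and all }\bar z .
\]
The integrand vanishes at $\xi=w$, and its $w$-derivative is $-\Theta_\xi\,\partial_w\lambda$. Hence $0=G'(w'')=\int\Theta_{w''}\,\partial_w\lambda\,d\mu$. By the assumption, $\mu$ is a Dirac mass. Choosing $\bar z$ at that point contradicts Lemma \ref{lnl}. So $\nu$ is a Dirac mass, which proves (C).

For \eqref{el}, $\Sigma''$ vanishes on a line $w_1-w_2=\text{constant}$. This line crosses the interior of at most two sides of a rectangle, and any other side is suitable. If $K'$ is a segment, the faces are points.
\cqfd

\section{Backward stability of oscillations}\label{sback}

This section does not use the system. Let $u$ be bounded and measurable on $\Omega$, let $w$ be a continuous function of $u$ with values in $[w^-,w^+]$, and let $S\ge0$ be a Radon measure. We assume that for every $k\in[w^-,w^+]$ and each sign there are functions $\rho,j$ with
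\begin{equation}\label{L}
M^{-1}(w-k)_\pm\le\rho\le M(w-k)_\pm,\qquad a\rho\le j\le b\rho,\qquad\partial_t\rho+\partial_xj\le MS,
\end{equation}
where $M\ge1$ and $-R\le a<b\le R$ are fixed. By Lemma \ref{lent}, each Riemann invariant $w_i$ of an entropy solution satisfies \eqref{L} with $[a,b]=[a_i,b_i]$.

A \emph{curve} is a Lipschitz function $x=\gamma(t)$ with $a\le\dot\gamma\le b$. It is \emph{regular} if $(t,\gamma(t))$ is a Lebesgue point of $u$ for almost every $t$. A time $t$ is \emph{regular} if $(t,x)$ is a Lebesgue point for almost every $x$. Almost every time is regular, and we always use Lebesgue values.

Fix regular times $t_0<t_1$ and a compact interval $I$. Put $h=t_1-t_0$ and $I^r=I+[-r,r]$, and assume that
\[
D=[t_0,t_1]\times I^{Rh}\subset\Omega .
\]

\subsection{Backward characteristics}

A \emph{particle} is a pair $(\tau,\gamma)$, where $\gamma$ is a curve on $[t_0,t_1]$ and $\tau\in[t_0,t_1]$. It is \emph{alive} on $[\tau,t_1]$.

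\begin{lemma}\label{lpart}
For each interval $J\subset I$, level $k$ and sign, there is a finite measure $\pi$ on particles such that:
\begin{enumerate}
\item the law of $\gamma(t_1)$ has a density between $M^{-1}$ and $M$ times $(w(t_1,\cdot)-k)_\pm\mathbf 1_J$;
\item $\int\!\int_\tau^{t_1}\varphi(t,\gamma(t))\,dt\,d\pi\le M\iint\varphi\,(w-k)_\pm$ for all Borel functions $\varphi\ge0$;
\item on $\{\tau>t_0\}$, the law of $(\tau,\gamma(\tau))$ is at most $MS$;
\item on $\{\tau=t_0\}$, the law of $\gamma(t_0)$ is at most $M(w(t_0,x)-k)_\pm\,dx$.
\end{enumerate}
In particular, almost every particle is regular while alive, with $\pm(w-k)>0$ almost everywhere along it.
\end{lemma}

\pr
with a mollifier $\omega_m$, set $\rho_m=\rho*\omega_m+1/m$, $j_m=j*\omega_m+a/m$ and $S_m=S*\omega_m$. Start particles at time $t_1$ with density $\rho_m\mathbf 1_J$, move them backward with velocity $j_m/\rho_m\in[a,b]$, and kill them at the rate $MS_m/\rho_m$. Let $\tau$ be the killing time, or $t_0$ if the particle is not killed.

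If $\mathcal J$ is the Jacobian of the flow, then $\frac d{dt}\log(\rho_m\mathcal J)\le MS_m/\rho_m$ along trajectories. So the living particles have density at most $\rho_m$, and the killing points have density at most $MS_m$. The particles stay in a compact set by Ascoli's theorem. Any weak limit of their laws satisfies items 2 and 3, and also item 1 because $t_1$ is regular.

Item 4 follows from item 2 by averaging over $[t_0,t_0+\eps]$, because $t_0$ is regular. For the last assertion, apply item 2 to the non-Lebesgue points and to the set $\{\pm(w-k)\le0\}$.
\cqfd

The next lemma is the non-crossing principle of \cite{Ma2}.

\begin{lemma}\label{lcross}
Let $\pi$ be as in Lemma \ref{lpart}. Let $g$ be a regular curve on a subinterval $[t',t_1]$, along which $(w-k)_\pm=0$ almost everywhere. Then $\pi$-almost no particle meets $g$ while alive.
\end{lemma}

\pr
let $T_\eps=\{t'\le t\le t_1,\ |x-g(t)|<\eps\}$. Since $g$ is regular, dominated convergence gives $\iint_{T_\eps}(w-k)_\pm=o(\eps)$. A particle with $|\gamma(t_1)-g(t_1)|\ge\eps$ which meets $g$ while alive spends a time at least $\eps/(b-a)$ alive in $T_\eps$. By item 2, these particles have measure $o(1)$. They form a set which increases as $\eps$ decreases, so this set is null. Finally, $\gamma(t_1)\ne g(t_1)$ almost surely by item 1.
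\cqfd

\subsection{Chains}

\begin{definition}[chain]
A $(\kappa_+,\kappa_-,\delta)$-chain in $I$ at time $t$ is a finite sequence of intervals $J_m\subset I$, ordered from left to right with disjoint interiors, together with levels $k_m\in[w^-,w^+]$. Its members are alternately \emph{peaks} (sign $+$) and \emph{troughs} (sign $-$), and
\[
\int_{J_m}(w(t,x)-k_m)_\pm\,dx\ge\kappa_\pm>0 .
\]
The level of each peak exceeds the levels of the adjacent troughs by at least $\delta\ge0$. The length of the chain is its number of members.
\end{definition}

We shall use the following \emph{deletion rule}. A member at an end of the chain may be deleted alone. An interior peak may be deleted together with the higher of its two neighbours, and an interior trough together with the lower one. The result is a chain with the same parameters.

A chain may involve many different levels. The point of the next proposition is that the dissipation is counted only once, and not once for each level.

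\begin{proposition}[backward stability]\label{pback}
Consider a $(\kappa_+,\kappa_-,\delta)$-chain in $I$ at time $t_1$, and let $\kappa=\min\kappa_\pm$. After deleting at most $8M^2S(D)/\kappa$ members by the deletion rule, one can attach to each remaining member $m$ two regular curves $\gamma_m^l,\gamma_m^r$ on $[t_0,t_1]$ such that:
\begin{enumerate}
\item they end in $J_m$, and $\pm(w-k_m)>0$ almost everywhere along them;
\item they lie strictly to the left of the two curves of the next member;
\item $\gamma_m^l(t_0)<\gamma_m^r(t_0)$ and
\[
\int_{\gamma_m^l(t_0)}^{\gamma_m^r(t_0)}(w(t_0,x)-k_m)_\pm\,dx\ge c_0\kappa_\pm,\qquad c_0=\frac1{6M^2}.
\]
\end{enumerate}
\end{proposition}

\pr
let $\pi_m$ be given by Lemma \ref{lpart} for the member $m$. Its mass is $\mu_m\ge\kappa_\pm/M$. Call a peak and a trough \emph{opposed} if the level of the peak is at least that of the trough. By Lemma \ref{lcross}, almost every pair of particles from two opposed members keeps its order strictly while both are alive.

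Call $m$ \emph{lasting} if $\pi_m(\tau=t_0)\ge\mu_m/2$, and then set $d_m=t_0$. Otherwise let $d_m>t_0$ be a median of $\tau$ for $\pi_m$. In both cases, choose a curve $g_m$ among the particles with $\tau\le d_m$. By Fubini's theorem and Lemma \ref{lcross}, we can do so in such a way that, for opposed $m$ and $m'$, the curve $g_m$ keeps its order with $g_{m'}$ and with almost every particle of $\pi_{m'}$, while both are alive.

Go through the non-lasting members in order of decreasing $d_m$. If a member is still present, call it \emph{charged} and apply the deletion rule to it. Let $\mathcal C(t)$ be the chain obtained after treating all members with $d_m>t$. Consecutive members of $\mathcal C(t)$ are opposed, and their curves $g_m$ are alive at time $t$. So the points $g_m(t)$, $m\in\mathcal C(t)$, are strictly increasing.

A charged member $m$ belongs to $\mathcal C(t)$ for all $t\ge d_m$. Let $E_m$ be the set of $(t,x)\in D$ such that $t\ge d_m$ and $x$ lies strictly between the points $g_{m'}(t)$ of the two neighbours $m'$ of $m$ in $\mathcal C(t)$. A missing neighbour imposes no condition. Almost every particle of $\pi_m$ with $\tau\ge d_m$ has $(\tau,\gamma(\tau))\in E_m$. Item 3 of Lemma \ref{lpart} therefore gives
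\[
MS(E_m)\ge\mu_m/2\ge\kappa/(2M).
\]
Each point belongs to at most two of the sets $E_m$. So at most $4M^2S(D)/\kappa$ members are charged, and at most twice as many are deleted.

The remaining members are lasting. For each of them, the law of $\gamma(t_0)$ on $\{\tau=t_0\}$ has no atom. Choose $\gamma^l_m$ in its leftmost third and $\gamma^r_m$ in its rightmost third. By Fubini's theorem, items 1 and 2 hold for almost every choice. The middle third has mass at least $\mu_m/6$, so item 3 follows from item 4 of Lemma \ref{lpart}.
\cqfd

\section{Smoothing effect for degenerate fields}\label{ssm}

\subsection{Statements}

\begin{theorem}[smoothing effect]\label{main}
Assume {\rm(H1)} and {\rm(H2)}, and that the $i$-th field has degeneracy at most $p$ on $K$. Assume one of the following:
\begin{itemize}
\item[(a)] property {\rm(C)} holds;
\item[(b)] the diameter of $K$ in the variables $w_j$, $j\ne i$, is at most the number $\eps_0$ of Lemma \ref{lnl}.
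\end{itemize}
Let $s=1/(p+1)$, and let $T\times I\subset\Omega$ be a compact rectangle. There are $C,\ell_0>0$ such that every entropy solution on $\Omega$ satisfies, for $0<\ell\le\ell_0$,
\begin{align}
\int_TTV^s\big(P_\ell w_i(t,\cdot)\big)\{I\}\,dt&\le C\,|\log\ell|^{p+3},\label{E1}\\
\int_T\int_I|w_i(t,x+\ell)-w_i(t,x)|^{p+1}\,dx\,dt&\le C\,\ell\,|\log\ell|^{p+3}.\label{E2}
\end{align}
\end{theorem}

\begin{corollary}[compactness implies regularity]\label{cor1}
Assume that all fields have degeneracy at most $p$. Then {\rm(C)} holds if and only if the entropy solutions are uniformly bounded in $W^{\sigma,p+1}_{loc}(\Omega)$ for every $\Omega$ and every $0<\sigma<1/(p+1)$.
\end{corollary}

\begin{corollary}[large solutions]\label{cor2}
On any box $K$, every entropy solution belongs:
\begin{enumerate}
\item to $W^{\sigma,2}_{loc}$ for all $\sigma<1/2$, if all fields are genuinely nonlinear;
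\item to $W^{\sigma,p+1}_{loc}$ for all $\sigma<1/(p+1)$, for the system \eqref{el} when $\Sigma''$ has a single zero, of order $p-1$.
\end{enumerate}
\end{corollary}

\begin{remark}\rm
Condition (b) holds for every small enough box around a state where the $i$-th field has degeneracy at most $p$. When $e\Sigma''(e)>0$ for $e\ne0$, the boxes $\{|w_1|,|w_2|\le r\}$ are invariant for the viscous approximation of \eqref{el}. So Corollary \ref{cor2} applies to the solutions constructed by DiPerna \cite{DP} from arbitrary bounded data.
\end{remark}

\begin{remark}\rm
For solutions whose entropy production is a measure of arbitrary sign, the optimal exponent for Burgers' equation is $1/3$ \cite{DW,GP}. We reach $1/2$ when $p=1$ because \eqref{L} is a one-sided inequality. The sign of the dissipation is also what gives the improvement in \cite{AMT2}.
\end{remark}

\begin{remark}\rm
Theorem \ref{opt} shows that $s$ is optimal in Theorem \ref{main}. The example falls under (b), and one of its other fields is linearly degenerate. We do not know whether the exponent can be raised when all fields have small degeneracy, as in \eqref{el}, nor whether the logarithms are needed.
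\end{remark}

In the proof we write $w=w_i$, and curves have slopes in $[a_i,b_i]$. For a curve $\gamma$ on $[t_0,t_1]$, with $h=t_1-t_0$, we set
\[
Q_\gamma=[t_0,t_1]\times[\gamma(t_1)-Rh,\gamma(t_1)+Rh].
\]
The times $t_0,t_1$ are regular, and all rectangles considered lie in $\Omega$.

\subsection{The other invariants along a curve}

The first step is to find a piece of the curve on which $z$ is almost constant. Compactness is used only here.

\begin{lemma}\label{lrest}
Under (a) or (b), there are $\eps_1,\theta>0$ with the following property. If $\gamma$ is a regular curve and $S(Q_\gamma)\le\eps_1h$, there are an interval $T'\subset[t_0,t_1]$ with regular endpoints and $|T'|\ge\theta h$, and a value $\bar z$, such that
\[
\int_{T'}|z(t,\gamma(t))-\bar z|\,dt\le\eps_0|T'| .
\]
\end{lemma}

\pr
under (b), take $T'=[t_0,t_1]$. Assume (a). By translation and scaling, $[t_0,t_1]=[0,1]$ and $\gamma(1)=0$. Divide $[1/3,2/3]$ into $N$ intervals of length $\vartheta=1/(3N)$. It suffices to find one of them on which the required inequality is strict, since we may then shrink it slightly to make its endpoints regular. Suppose that there is none. In what follows, $c$ and $C$ do not depend on $N$.

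\textbf{First step: a chain on the curve.} On each interval, take for $\bar z$ the medians $\bar w_j$ of the functions $w_j(t,\gamma(t))$. With $\alpha=\eps_0/(8n)$, there are $j\ne i$ and a sign such that $\int(w_j-\bar w_j)_\pm\ge4\alpha\vartheta$. Choose $k\in\alpha\Z$ with $\pm(k-\bar w_j)\in[\alpha,2\alpha]$. Then both integrals $\int(w_j-k)_+$ and $\int(w_j-k)_-$ over this interval are at least $\alpha\vartheta/2$. There are finitely many possible pairs $(j,k)$, so at least $cN$ intervals share the same pair. We declare these intervals to be alternately peaks and troughs of level $k$.

\textbf{Second step: transport.} Suppose that $j>i$, and use the coordinates $(y,t)$ with $y=x-\gamma(t)$. If $(\eta,q)$ is one of the pairs of Lemma \ref{lent} for the $j$-th family, then
\[
\partial_y(q-\dot\gamma\eta)+\partial_t\eta\le MS,\qquad(a_j-b_i)\,\eta\le q-\dot\gamma\eta\le(b_j-a_i)\,\eta .
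\]
So $w_j$ satisfies \eqref{L}, with other constants and with $y$ in the role of time. For $j<i$ the same holds with $y=\gamma(t)-x$. The change of variables is bi-Lipschitz and preserves area. In particular $y=0$ is a regular time.

The first step gives a $(c\vartheta,c\vartheta,0)$-chain of length at least $cN$ at $y=0$. Proposition \ref{pback} deletes at most $C\eps_1N$ members. Fix $\eps_1$ and $y_0>0$ small, independently of $N$. For almost every $y\in\,]-y_0,0[$, we obtain a $(c\vartheta,c\vartheta,0)$-chain of level $k$ and length at least $cN$, contained in $1/4<t<3/4$.

\textbf{Third step: contradiction.} Group the members of this chain in consecutive pairs. At least $cN$ pairs span an interval of length at most $C\vartheta$. Let $\tilde w_j$ be the mollification of $w_j$ at scale $\sqrt\vartheta$ in the variables $(t,x)$. It varies by at most $C\sqrt\vartheta$ on such an interval. Hence the integral of $|w_j-\tilde w_j|$ over the interval is at least $c\vartheta-C\vartheta^{3/2}$. Summing over the pairs and integrating in $y$ gives, for large $N$,
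\[
\|w_j-\tilde w_j\|_{L^1([1/4,3/4]\times[-R/2,R/2])}\ge c .
\]
By (C), the left-hand side tends to $0$ as $N\to\infty$, uniformly over all entropy solutions on $]0,1[\,\times\,]-R,R[$. So we get a contradiction for a value of $N$ which does not depend on $u$ or $\gamma$.
\cqfd

\subsection{Oscillations grow backward in time}

\begin{lemma}\label{lgrow}
Let $\gamma_-<\gamma<\gamma_+$ be regular curves on $[t_0,t_1]$, and let $A$ be the closed region between $\gamma_-$ and $\gamma_+$. Assume that $w>k$ almost everywhere on $\gamma$, that $w<k-r$ almost everywhere on $\gamma_\pm$ for some $r>0$, and that $S(Q_\gamma)\le\eps_1h$. Then
\[
\int_{\gamma_-(t_0)}^{\gamma_+(t_0)}\big(w(t_0,x)-(k-r)\big)_+dx\ \ge\ 2c_1\,h\,r^{p+1}-C_1S(A),
\]
where $c_1,C_1>0$ depend only on the system and on $K$.
\end{lemma}

\pr
take $T'=[s_0,s_1]$ and $\bar z$ from Lemma \ref{lrest}, and use this $\bar z$ in \eqref{Vk}. For $\xi\in[k-r,k]$, the flux of $V^\xi$ through $\gamma$ is
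\[
F(\xi)=\int_{T'}\big(q^\xi-\dot\gamma\,\eta^\xi\big)\big(u(t,\gamma(t))\big)\,dt .
\]
Since $w>k$ on $\gamma$, the function $F$ is smooth and $F'(\xi)=-|T'|\,e^{\Lambda\xi}G(\xi)$. Here $G$ is the function of Lemma \ref{lnl} for the distribution of $(u,\dot\gamma)$ along $\gamma$ on $T'$. Therefore
\[
\max_{1\le j\le p+1}|F^{(j)}(k)|\ge c|T'|,\qquad|F^{(p+2)}|\le C|T'| .
\]
Taylor's formula and the equivalence of norms on polynomials of degree $p+1$ give, for $r'\le\min(r,1)$,
\[
\max_{[k-r',k]}|F|\ge|T'|\big(c\,r'^{\,p+1}-C\,r'^{\,p+2}\big).
\]
Take $r'=\min(r,r_0)$ with $r_0$ small. Since $r\le w^+-w^-$, we find $\xi\in[k-r,k]$ with $|F(\xi)|\ge c\,h\,r^{p+1}$.

Now integrate the inequality $\operatorname{div}V^\xi\le MS$ over regions bounded by regular curves and regular times. This is justified by mollification, because the mollified field converges boundedly at almost every boundary point. The field $V^\xi$ vanishes on $\gamma_\pm$. Let $m_l(t)$ and $m_r(t)$ be the nonnegative integrals of $\eta^\xi$ over $[\gamma_-(t),\gamma(t)]$ and $[\gamma(t),\gamma_+(t)]$. We obtain
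\[
m_l(s_0)\ge F(\xi)-MS(A),\qquad m_r(s_0)\ge-F(\xi)-MS(A),
\]
\[
(m_l+m_r)(t_0)\ge(m_l+m_r)(s_0)-MS(A).
\]
Whatever the sign of $F(\xi)$, it follows that $(m_l+m_r)(t_0)\ge|F(\xi)|-2MS(A)$. We conclude with $\eta^\xi\le M(w-(k-r))_+$.
\cqfd

Denote by $N(t;\kappa,\delta,I)$ the largest length of a $(\kappa,\kappa,\delta)$-chain in $I$ at time $t$. Each member has width at least $c\kappa$, so
\begin{equation}\label{triv}
N(t;\kappa,\delta,I)\le C|I|/\kappa .
\end{equation}

\begin{proposition}[doubling]\label{pdouble}
There are constants $C_*$ and $C$ with the following property. Let $0<2r\le\delta\le w^+-w^-$ and $h=C_*\kappa\,r^{-p-1}$. If $t$, $t-h$ and $t-2h$ are regular, then
\[
N(t;\kappa,\delta,I)\le N(t-2h;2\kappa,\delta-2r,I^{2Rh})+4+\frac C\kappa\,S\big([t-2h,t]\times I^{2Rh}\big).
\]
\end{proposition}

\pr
we enlarge first the peaks, then the troughs.

\textbf{First step.} Consider a $(\kappa_+,\kappa_-,\delta)$-chain in $I$ at time $t_1$, with $r\le\delta$. Put $t_0=t_1-h$, $\kappa'=c_1hr^{p+1}$ and $\underline\kappa=\min(\kappa_+,\kappa_-,\kappa')$. We claim that there is a $(\kappa',c_0\kappa_-,\delta-r)$-chain in $I^{Rh}$ at time $t_0$ whose length is smaller by at most $2+CS(D)/\underline\kappa$.

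Apply Proposition \ref{pback} and renumber the remaining members. Discard the peaks at the two ends, if there are any. For each other peak $m$, consider the three curves
\[
\gamma^r_{m-1}<\gamma^l_m<\gamma^l_{m+1}.
\]
Let $A_m$ be the closed region between the outer two, and let $Q_m=Q_{\gamma_m^l}$. Call the peak \emph{bad} if $C_1S(A_m)>\kappa'$ or $S(Q_m)>\eps_1h$.

Each point belongs to at most two of the sets $A_m$. It belongs to at most $C(1+h/\underline\kappa)$ of the sets $Q_m$, because $\gamma_m^l(t_1)\in J_m$ and $|J_m|\ge c\underline\kappa$. Since $h\ge c\kappa'$, there are at most $CS(D)/\underline\kappa$ bad peaks.

At time $t_0$, give each trough the interval $[\gamma_m^l(t_0),\gamma_m^r(t_0)]$ and its former level. Give each peak the interval $[\gamma_{m-1}^r(t_0),\gamma_{m+1}^l(t_0)]$ and the level $k_m-r$. These intervals are ordered and have disjoint interiors. The troughs have mass at least $c_0\kappa_-$. By Lemma \ref{lgrow}, the peaks which are not bad have mass at least $\kappa'$. Removing the bad peaks by the deletion rule proves the claim.

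\textbf{Second step.} Changing $w$ into $-w$ gives the same claim with peaks and troughs exchanged. Applying the two claims in turn transforms the parameters as follows:
\[
(\kappa,\kappa,\delta)\longrightarrow(\kappa',c_0\kappa,\delta-r)\longrightarrow(c_0\kappa',\kappa',\delta-2r).
\]
We choose $C_*=2/(c_0c_1)$, so that $c_0\kappa'=2\kappa$.
\cqfd

\subsection{Proof of the smoothing effect}

\noindent{\bf\textit{Proof of Theorem \ref{main}:}}

\textbf{First step: counting chains.} Fix a compact rectangle $T\times I\subset\Omega$. Choose $h_*>0$ so small that its closed neighbourhood $D'$, of size $4h_*$ in time and $4Rh_*$ in space, lies in $\Omega$. Let $\kappa\le1/2$ and $0<\delta\le w^+-w^-$. Let $L$ be a positive integer of order $|\log\kappa|$, and set
\[
r=\frac\delta{4L},\qquad\kappa_m=2^m\kappa,\qquad h_m=C_*\kappa_mr^{-p-1},\qquad t_m=2\sum_{l<m}h_l .
\]
Let $m_*$ be the first index with $h_{m_*}>h_*$. Since $r\le w^+-w^-$, we can choose $L\le C|\log\kappa|$ so that $m_*\le L$. Moreover $t_{m_*}\le4h_*$.

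For almost every $t\in T$ we apply Proposition \ref{pdouble} $m_*$ times. The gap remains at least $\delta/2\geq 2r$. At the end we use \eqref{triv}, with $\kappa_{m_*}\ge c\,r^{p+1}$. This gives
\[
N(t;\kappa,\delta,I)\le Cr^{-p-1}+4L+C\sum_{m<m_*}\frac1{\kappa_m}S\big(D'\cap([t-t_{m+1},t-t_m]\times\R)\big).
\]
The integral over $T$ of the $m$-th term of the sum is at most $2h_mS(D')/\kappa_m\le Cr^{-p-1}$. Hence $N(\cdot\,;\kappa,\delta,I)$ is bounded almost everywhere by a function whose integral over $T$ is at most
\begin{equation}\label{count}
CLr^{-p-1}\le C\,|\log\kappa|^{p+2}\,\delta^{-p-1}.
\end{equation}

\textbf{Second step: the estimate \eqref{E1}.} Consider the finite sequence of the values of $P_\ell w(t,\cdot)$ on the cells meeting $I$. A \emph{zigzag} is a subsequence whose increments alternate in sign; these increments are its \emph{legs}. Let $Z_t(\Delta)$ be the largest number of legs of a zigzag whose legs all have size at least $\Delta$.

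Such a zigzag defines a chain of cells, with levels $\Delta/4$ below its maxima and $\Delta/4$ above its minima. By Jensen's inequality, this is a $(\ell\Delta/4,\ell\Delta/4,\Delta/2)$-chain. Applying \eqref{count} on a slightly larger interval, with $\kappa=\ell^2/8$, we get
\begin{equation}\label{zig}
\int_TZ_t(\Delta)\,dt\le C\,|\log\ell|^{p+2}\,\Delta^{-p-1}\qquad\text{for }\Delta\ge\ell/2 .
\end{equation}

Let $Y_t(\Delta)$ be the largest number of increments of size at least $\Delta$ in a subdivision of $I$. We claim that
\begin{equation}\label{comb}
\Delta\,Y_t(\Delta)\le8\int_0^\infty Z_t\big(\max(\varrho,\Delta/2)\big)\,d\varrho .
\end{equation}
Indeed, at least half of these increments have the same sign, say positive. Keep only those, and merge two consecutive ones whenever the drop between them is less than $\Delta/2$. We obtain a zigzag with legs of size at least $\Delta/2$, and with total variation at least $\Delta Y_t(\Delta)/4$.

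Now remove its shortest leg repeatedly. We delete both endpoints of an interior leg, or the outer endpoint of an extreme leg. Suppose that there are $m$ legs and that the shortest has size $\varrho$, so that $Z_t(\varrho)\ge m$. The removal leaves a zigzag with fewer legs, all of size at least $\varrho$, and lowers the total variation by at most $2\varrho$. So the initial total variation is at most
\[
2\sum_{m\ge1}\sup\{\varrho\ge\Delta/2:\ Z_t(\varrho)\ge m\}=2\int_0^\infty Z_t\big(\max(\varrho,\Delta/2)\big)\,d\varrho,
\]
where an empty supremum is $0$. This proves \eqref{comb}.

Since $p\ge1$, \eqref{zig} and \eqref{comb} give $\int_TY_t(\Delta)\,dt\le C|\log\ell|^{p+2}\Delta^{-p-1}$ for $\Delta\ge\ell$. A subdivision has at most $C/\ell$ nonzero increments, so
\[
TV^s\big(P_\ell w(t,\cdot)\big)\{I\}\le C\ell^{\,p}+\sum_{\Delta=2^m\ell\,\le\,w^+-w^-}(2\Delta)^{p+1}Y_t(\Delta),
\]
where $m\geq0$. The sum has $O(|\log\ell|)$ terms, and \eqref{E1} follows.

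\textbf{Third step: the estimate \eqref{E2}.} Let $\|\cdot\|$ be the $L^{p+1}$ norm on a compact rectangle of $\Omega$, and put $\omega(\ell)=(\ell|\log\ell|^{p+3})^s$. The functions $P_{\ell/2}w-P_\ell w$ and $P_\ell w(\cdot,\cdot+\ell)-P_\ell w$ are controlled on each cell by one increment between adjacent cells. So \eqref{E1}, on a larger rectangle, bounds their norms by $C\omega(\ell)$. Summing over dyadic scales gives $\|w-P_\ell w\|\le C\omega(\ell)$, and \eqref{E2} follows from the triangle inequality.
\cqfd

\noindent{\bf\textit{Proof of Corollaries \ref{cor1} and \ref{cor2}:}}
assume (C). Since $u$ is a Lipschitz function of $(w_1,\dots,w_n)$, it satisfies \eqref{E2}. Let $u^\ell$ be its mollification in $x$ at scale $\ell$. Then $\|u-u^\ell\|\le C\omega(\ell)$, and \eqref{sys} gives $\|\partial_tu^\ell\|\le C\omega(\ell)/\ell$. So the increments of $u$ in time are also bounded by $C\omega(\ell)$, which yields the bound in $W^{\sigma,p+1}_{loc}$ for $\sigma<s$. The converse is the compactness of the Sobolev embedding. Corollary \ref{cor2} follows from Proposition \ref{pcomp}.
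\cqfd

\section{Optimality of the exponent}\label{sopt}

\begin{theorem}[optimality]\label{opt}
Let $p\ge1$ be an integer. There is a smooth $3\times3$ system which satisfies {\rm(H1)} and {\rm(H2)} near the origin, whose second field has degeneracy $p$ at the origin, and which has the following property. For every small box $K$ containing the origin in its interior, there are $c>0$, a sequence $\ell_m\to0$ and entropy solutions $u^m:\,]0,1[^2\to K$ such that
\[
\iint_{[1/4,3/4]^2}|w_2^m(t,x+\ell_m)-w_2^m(t,x)|\,dx\,dt\ge c\,\ell_m^{1/(p+1)} .
\]
In particular, there is no uniform bound for $w_2$ in $W^{\sigma,1}_{loc}$ when $\sigma>1/(p+1)$.
\end{theorem}

In the example, a stationary wave of the first family modulates the dissipation of a train of shocks of the third family. Each shock then imprints a new oscillation on $w_2$.

\medskip
\pr

\textbf{First step: the system.} Let $g(v)=v+v^{p+1}/(p+1)$. Let $\psi$ be a smooth odd function, flat at $0$, such that for each $\varsigma=8^{-j}$, $j\ge2$,
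\[
2\psi=e^{-1/\varsigma}\ \text{ on }[0.9\,\varsigma,\varsigma],\qquad2\psi=-e^{-1/\varsigma}\ \text{ on }[1.8\,\varsigma,2\varsigma].
\]
Define the smooth function $\phi$ by $\phi(0)=0$ and $\psi'(b)=b\,\phi'(b)$. The unknowns are $(w_1,w_2,w_3)=(a,v,b)$, and the system is
\begin{equation}\label{ex}
\begin{aligned}
\partial_ta&=0,\\
\partial_t\big(v+g(v)+\phi(b)+a\psi(b)\big)+\partial_x\big(g(v)+\phi(b)\big)&=0,\\
\partial_t\big(b+ab^2/2\big)+\partial_xb&=0 .
\end{aligned}
\end{equation}
The conserved quantities $u=(u_1,u_2,u_3)$ are coordinates near the origin. For smooth solutions, \eqref{ex} is diagonal in $(a,v,b)$, with speeds
\[
\lambda_1=0,\qquad\lambda_2=\frac{1+v^p}{2+v^p},\qquad\lambda_3=\frac1{1+ab}.
\]
So (H1) holds on small boxes, and the second field has degeneracy $p$ at the origin.

The entropy equations give $\partial_aq=0$ and $\partial_v\partial_bq=0$. Hence all entropy pairs have the form
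\[
\eta=E(a)+A(v)+H(v)+B(b)+a\Gamma(b),\qquad q=H(v)+B(b),
\]
with $H'=g'A'$ and $\Gamma'=bB'$. The choice $E=a^2$, $A=v^2$, $B=b^2$, $\Gamma(0)=0$ gives (H2).

We have $\partial_{u_2}\eta=A'(v)$ and $\partial_{u_3}\eta=B'(b)-A'(v)\phi'(b)$. Evaluating $D^2\eta$ on the vectors $\partial_vu$ and $\partial_bu$ shows that a convex entropy satisfies
\begin{equation}\label{cvx}
A''(v)\ge0,\qquad B''(b)\ge A'(v)\,\phi''(b)\qquad\text{on }K .
\end{equation}

\textbf{Second step: the solutions.} We use the coordinates $(\tau,x)$, where $\tau=t-x$. The last two equations of \eqref{ex} become
\[
\partial_\tau\big(v+a\psi(b)\big)+\partial_x\big(g(v)+\phi(b)\big)=0,\qquad\partial_\tau(ab^2/2)+\partial_xb=0 .
\]
Fix $\varsigma=8^{-j}$ so small that $[-2\varsigma,2\varsigma]$ is contained in the $b$-side of $K$. For small $\delta>0$, put
\[
\mu=e^{-1/\varsigma}\delta,\qquad\ell=\frac{\delta\mu^p}4,\qquad a(x)=\delta\Big(1+\cos\frac{2\pi x}\ell\Big),\qquad X(x)=\frac\delta\varsigma+\int_0^xa .
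\]
Let $d_k=\delta$ for even $k$, and $d_k=2\delta$ for odd $k$. On the strip $3k\delta<\tau<3(k+1)\delta$, define
\[
b=\frac{\tau-3k\delta-d_k}{X(x)},\qquad0<x<1 .
\]
In each strip, $\partial_xb+ab\,\partial_\tau b=0$. Across the line $\tau=3k\delta$, the function $b$ jumps from $\sigma_k(x)=d_k/X(x)$ to $-\sigma_k(x)$. So the third equation holds. Since $\delta/X\in[0.9\,\varsigma,\varsigma]$, we have $2\psi(\sigma_k)=(-1)^ke^{-1/\varsigma}$.

The second equation then reduces to
\begin{equation}\label{kick}
\begin{gathered}
\partial_\tau v+\partial_xg(v)=0\quad\text{in each strip},\\
[v]=2a\psi(\sigma_k)=(-1)^k\mu\Big(1+\cos\frac{2\pi x}\ell\Big)\quad\text{at }\tau=3k\delta .
\end{gathered}
\end{equation}
We solve \eqref{kick} for $x\in\R$, taking the Kruzhkov solution in each strip. We start from $v=5\mu$, just before a line $\tau=3k\delta\le-1$ with $k$ even. The solution is $\ell$-periodic in $x$, and its mean is alternately $6\mu$ and $5\mu$.

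We claim that, just before each jump, $v$ differs from its mean by at most $\mu/10$. If this holds at one jump, then $v\in[\mu,8\mu]$ after it, and in the whole next strip by the maximum principle. On this interval $g''\ge\mu^{p-1}$. At the end of the strip, Oleinik's inequality \cite{Ol} bounds the oscillation of $v$ by $\ell/(3\delta\mu^{p-1})=\mu/12$. The claim follows by induction. In particular, $(a,v,b)\in K$ for small $\delta$.

\textbf{Third step: the entropy inequalities.} Let $\eta$ be convex. Its production is
\[
\partial_\tau\big(E(a)+A(v)+a\Gamma(b)\big)+\partial_x\big(H(v)+B(b)\big).
\]
In each strip this equals $\partial_\tau A(v)+\partial_xH(v)$, which is nonpositive because $A$ is convex. On the line $\tau=3k\delta$ its density is $[A(v)]+a[\Gamma(b)]$. With $\sigma=\sigma_k(x)$, an integration by parts gives
\[
[v]=a\int_{-\sigma}^\sigma\phi''(b)\,\frac{\sigma^2-b^2}2\,db,\qquad[\Gamma(b)]=-\int_{-\sigma}^\sigma B''(b)\,\frac{\sigma^2-b^2}2\,db .
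\]
Write $[A(v)]=A'(v^*)[v]$, with $v^*$ between the two values of $v$. The density is then
\[
a\int_{-\sigma}^\sigma\big(A'(v^*)\phi''(b)-B''(b)\big)\,\frac{\sigma^2-b^2}2\,db ,
\]
which is nonpositive by \eqref{cvx}, since $a\ge0$. So we have an entropy solution.

\textbf{Fourth step: the lower bound.} Set
\[
\hat v(\tau)=\frac1\ell\int_0^\ell v(\tau,x)\,e^{-2\pi\mathrm i(x-\tau)/\ell}\,dx .
\]
Just after each jump, $|\hat v|\ge\mu/2-\mu/10$. In each strip, \eqref{kick} gives
\[
|\hat v'|\le2\pi(8\mu)^{p+1}/\ell\le C\mu/\delta .
\]
Hence $|\hat v|\ge\mu/4$ for $0<\tau-3k\delta<c\delta$, where $c$ depends only on $p$.

The translation of $x$ by $\ell/4$ at fixed $t$ is $(\tau,x)\mapsto(\tau-\ell/4,x+\ell/4)$. It changes $\hat v(\tau)$ into $-\hat v(\tau-\ell/4)$. Since $\ell/\delta\to0$, we obtain for small $\delta$ and $\ell/4<\tau-3k\delta<c\delta$
\[
\frac1\ell\int_0^\ell|v(\tau-\ell/4,x+\ell/4)-v(\tau,x)|\,dx\ge|\hat v(\tau-\ell/4)+\hat v(\tau)|\ge\frac\mu4 .
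\]
These values of $\tau$ fill a fixed proportion of each strip. So the integral in the statement, with the shift $\ell/4$, is at least $c\mu$. Finally, $\mu$ is a fixed multiple of $\ell^{1/(p+1)}$, and we let $\delta\to0$.
\cqfd

\end{document}
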